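\documentclass[12pt,twoside]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\def\E{{\mathbb E}}
\def\EE{{\mathbf E}}
\def\PP{{\mathbf P}}
\def\cE{{\mathcal E}}
\def\cP{{\mathcal P}}
\def\Ent{\operatorname{Ent}}
\def\dist{\operatorname{dist}}

\title[Interfaces in a random potential]{Two-dimensional interfaces\\ in a random potential:\\ a roughness estimate\\ and the existence of Gibbs measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study real-valued interfaces over $\Z^2$ with Hamiltonian
$$\sum_{x,i}V(\nabla_i\varphi(x))+\sum_x\eta_x(\varphi(x)),$$
where $V$ is convex with quadratic growth and $\eta$ is a quenched, short-range Gaussian potential. When $\eta=0$, it is classical that there is no infinite-volume Gibbs measure.

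We show that arbitrarily weak disorder reverses this conclusion. At every positive temperature there are, almost surely, uncountably many Gibbs measures with asymptotically planar samples, and their slopes form a set of Hausdorff dimension at least one. By contrast, the interface delocalizes under any boundary conditions which do not depend on the disorder.

The main step is the bound $1/2$ on the roughness exponent, for non-quadratic $V$ and a set of slopes of positive measure.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

The subject of this paper is the formal Hamiltonian
\begin{equation}\label{ham}
H(\varphi)=\sum_{x\in\Z^2}\sum_{i=1}^2V(\nabla_i\varphi(x))+\sum_{x\in\Z^2}\eta_x(\varphi(x)),
\end{equation}
where $\varphi:\Z^2\to\R$ and $\nabla_i\varphi(x)=\varphi(x+e_i)-\varphi(x)$.

The graph of $\varphi$ is an elastic surface in three-dimensional space, and the random functions $\eta_x$ represent the impurities of the medium. This is the usual effective description of a domain wall in a ferromagnet with random couplings.

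We ask whether such a surface can be in equilibrium, in infinite volume, at a finite distance from the origin. In other words, does \eqref{ham} have a Gibbs measure?

Without disorder it does not. The invariance under $\varphi\mapsto\varphi+c$ cannot be broken in two dimensions, and only the gradient of $\varphi$ has an infinite-volume law \cite{BLL,DS,FS}.

The known results with disorder point in the same direction. Using the method of \cite{AW}, Bovier and K\"ulske \cite{BK} excluded translation-covariant Gibbs states for the integer-valued solid-on-solid model in a random medium. For random linear potentials, covariant gradient Gibbs measures also fail to exist \cite{EK}. Dembin, Elboim, Hadas and Peled \cite{DEHP} studied \eqref{ham} for quadratic $V$ at zero temperature. They proved that, in a box of side $L$ with zero boundary values, the height of the minimizer has order between $L^{2/5}$ and $L^{1/2}$. Thus disorder makes the surface much rougher.

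These results concern covariant states or fixed boundary values, and so they leave the existence question open. A related long-standing problem is whether the disordered Ising ferromagnet has non-constant ground configurations. Bassan, Gilboa and Peled \cite{BGP} answered it for weak disorder in ambient dimension at least four, where the interface with flat boundary values is localized.

Here we show that \eqref{ham} does have Gibbs measures, in spite of its roughness. They arise from boundary conditions which are tuned to the disorder.
\bigskip

We work under the following hypotheses, denoted by $(A)$:
\begin{itemize}
\item $V\in C^2(\R)$, and there are $\lambda,\Lambda>0$ such that $0\le V''\le\Lambda$ and $V(t)\ge\lambda t^2$.
\item $\eta_x(h)=\varepsilon\, W_x(b(h-\cdot))$, where $\varepsilon>0$, the $W_x$ are independent white noises on $\R$, and $b\in C_c^\infty((-1,1))$ is nonnegative with integral one.
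\end{itemize}
The disorder is the smoothed white noise considered in \cite{DEHP}. Multiplying $H$ by a positive number preserves $(A)$. We may therefore set the temperature equal to one, and all our statements hold at every positive temperature.

For finite $\Delta\subset\Z^2$ and $\tau:\Z^2\to\R$, let $H_\Delta$ be the sum of the terms of \eqref{ham} which involve a site of $\Delta$. Let $\gamma^\tau_\Delta$ be the probability measure on $\R^\Delta$ with density proportional to $e^{-H_\Delta}$, where $\varphi=\tau$ outside $\Delta$. For a given $\eta$, a \emph{Gibbs measure} is a probability measure on $\R^{\Z^2}$ whose conditional distributions in finite sets are the $\gamma_\Delta^\tau$.
\bigskip

Our first result is a finite-volume estimate. To state it, let $L\ge8$ be a power of $2$ and $\T=(\Z/L\Z)^2$. We write $\bar\psi$ for the average of $\psi:\T\to\R$. Given a slope $p\in\R^2$, we set
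\begin{equation}\label{torus}
H_p(\psi)=\sum_{x\in\T}\sum_{i=1}^2V(p_i+\nabla_i\psi(x))+\sum_{x\in\T}\eta_x(\psi(x))+U(\bar\psi),
\end{equation}
where $U(t)=\sqrt{L^2+Lt^2}$. The last term only serves to confine the mean height. Let $\mu_p$ be the probability measure with density proportional to $e^{-H_p}$.

We write $\E$ for the expectation over $\eta$, and $\EE$, $\PP$ for the joint expectation and probability over $\eta$ and $\psi\sim\mu_p$. For lattice points, $|x-y|$ is the distance in the maximum norm.

\begin{thm}\label{ROUGH}
Assume $(A)$. There are $C>0$ and deterministic compact sets $\cP_L\subset\{|p|\le C\}$, of Lebesgue measure at least $1/C$, with the following property. For each $\zeta\in(1/2,1)$ there is $C_\zeta$, independent of $L$, such that
$$\EE|\psi(x)-\psi(y)|^2\le C_\zeta|x-y|^{2\zeta}\qquad\mbox{and}\qquad\EE|\psi(x)|\le C_\zeta L^\zeta$$
for all $p\in\cP_L$ and $x,y\in\T$.
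\end{thm}

The exponent $1/2$ is that of the upper bound in \cite{DEHP}. The proof there relies on an exact identity for the effect of a deformation on a quadratic energy, which is not available for general $V$. We keep two of its ingredients: the law of $\eta$ is unchanged when each column is shifted separately, and the energy is concentrated conditionally on part of the disorder.

In place of the identity we use the convexity of the averaged free energy in the boundary values. This is the continuous form of L-convexity \cite{Mur}. The restriction to slopes at which the free energy is curved is familiar from first-passage percolation \cite{NP}.

We come to the main result. For $p\in\R^2$ and $\zeta<1$, let
$$\Omega_{p,\zeta}=\Big\{\varphi\in\R^{\Z^2}:\ \sup_{n\ge1}\ n^{-2-2\zeta}\sum_{|x|\le n}|\varphi(x)-p\cdot x|^2<\infty\Big\}.$$
These are tail events, and they are disjoint for different $p$.

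\begin{thm}\label{GIBBS}
Assume $(A)$ and let $\zeta\in(1/2,1)$. For almost every $\eta$, the set
$$\Sigma_\zeta=\{p\in\R^2:\mbox{ some Gibbs measure is carried by }\Omega_{p,\zeta}\}$$
has Hausdorff dimension at least $1$.

In particular, \eqref{ham} almost surely has uncountably many mutually singular Gibbs measures.
\end{thm}

The mechanism is as follows. A surface with given slope and mean height is unlikely to pass near the origin, but there is a three-parameter family of such surfaces. By Theorem~\ref{ROUGH}, two of them with different slopes can stay close only along a strip. If the roughness exponent is below $2/3$, these overlaps are so small that the family fills a positive fraction of space.

This is the $L^2$ method of C\'ordoba \cite{Cor} for Kakeya problems. It parallels Marstrand's theorem \cite{Mar} that a subset of $\R^3$ containing a translate of every plane has positive measure. For lines in the plane, a similar count is Newman's heuristic argument against bigeodesics (see \cite{ADH}).

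We must also show that thermal fluctuations do not move the surface away. This is the only place where $\varepsilon>0$ is needed. We use Gaussian integration by parts with two replicas, as is done for directed polymers in \cite{CH}.

Our last statement shows that the boundary conditions must depend on the disorder.

\begin{thm}\label{DELOC}
Assume $(A)$. Let $n\ge2$, let $\Delta\supset\{|x|\le n\}$ be finite, and let $\tau$ be deterministic. Then, for every $h\ge1$,
$$\E\,\gamma_\Delta^\tau(|\varphi(0)|\le h)\le \frac{Ch}{(\log n)^{1/3}},$$
where $C$ depends only on $\Lambda$.
\end{thm}

This is a short adaptation of Pfister's proof \cite{Pf} of the Mermin--Wagner theorem. Related bounds are in \cite{KO,DEHP}.

We do not determine the exact dimension of $\Sigma_\zeta$. Also, the continuity of the heights is essential in our proofs, so that we make no claim about integer-valued or Ising interfaces.

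Section~\ref{BASIC} collects some properties of the free energy. The three theorems are then proved in order.

\section{Free energy estimates for the model \eqref{ham}}\label{BASIC}

The constants $C,c>0$ may depend on $V$, $b$, $\varepsilon$ and on the exponents in use. The length scales $a,\rho,R,r,L$ are always powers of $2$.

\subsection{Pinned free energies}

We use three kinds of lattice graphs: the torus $\T$, cylinders $\{0,\dots,R\}\times\Z/L\Z$, and rectangles. Edges lying along the boundary of a cylinder or rectangle have weight $c_e=1/2$, and all others have weight $1$. With $p_e=p_i$ for an edge in the direction $e_i$, we set
$$\cE(\psi)=\sum_ec_eV(p_e+\nabla_e\psi)+\kappa U(\bar\psi).$$
Here $\kappa\in[0,1]$ on the torus, and $\kappa=0$ otherwise.

Given a set $\Gamma$ of sites and $g\in\R^\Gamma$, we define
\begin{equation}\label{pinned}
T_\Gamma(g)=-\log\int\exp\Big(-\cE(\psi)-\sum_{x\notin\Gamma}\eta_x(\psi(x))\Big)\prod_{x\notin\Gamma}d\psi(x),
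\end{equation}
where $\psi=g$ on $\Gamma$. We require that $\Gamma\ne\emptyset$ or $\kappa>0$. A function defined on a larger set is restricted to $\Gamma$ when it is an argument of $T_\Gamma$.

The variable $\sup_h|\eta_x(h)|/(1+|h|)$ has all moments. Hence \eqref{pinned} is finite and integrable, locally uniformly in $g$.

We denote by $\E_S$ the integration over $(\eta_x)_{x\in S}$ alone. Adding functions $k_x\in L^2(\R)$ to the noises $W_x$, $x\in S'$, changes $T_\Gamma(g)$ by at most $C|S'|^{1/2}(\sum\|k_x\|^2_{L^2})^{1/2}$. The Gaussian concentration inequality \cite[Theorem 5.5]{BLM} therefore gives
\begin{equation}\label{conc}
\E\exp\big(t\,(\E_ST_\Gamma(g)-\E_{S'}T_\Gamma(g))\big)\le e^{Ct^2|S'|}
\end{equation}
for $S\subset S'$ and $t\in\R$. The same holds if the integral in \eqref{pinned} is restricted to a deterministic set of positive measure.

The next lemma, which is standard (see \cite{RZ}), allows us to use \eqref{conc} for random $g$. We write $\Ent$ for the Shannon entropy.

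\begin{lemma}\label{select}
Let $(Y_j)$ be a countable family with $\E e^{tY_j}\le e^{vt^2}$ for all $t\in\R$. Let $\mathbf j$ be a random index, with arbitrary dependence on the family. Then
$$\E|Y_{\mathbf j}|\le 2\sqrt{v\,(1+\Ent\mathbf j)}.$$
\end{lemma}

\begin{proof}
Let $\pi$ be the law of $\mathbf j$. For $t>0$, Jensen's inequality gives
$$t\,\E|Y_{\mathbf j}|-\Ent\mathbf j=\E\log\big(\pi(\mathbf j)e^{t|Y_{\mathbf j}|}\big)\le\log\sum_j\pi(j)\E e^{t|Y_j|}\le1+vt^2.$$
It remains to optimize in $t$.
\end{proof}

We write $f''\le A$ to mean that $f(t)-At^2/2$ is concave. This property is preserved by averaging. By H\"older's inequality, it is also preserved by the operation $f\mapsto-\log\int e^{-f}$. For a function $s$ on the graph, let
$$N(s)^2=\Lambda\sum_e|\nabla_es|^2+\bar s^2.$$

\begin{lemma}\label{shear}
Let $\Gamma\subset S$. For almost every value of the disorder outside $S$, all $g$, and all $s$ vanishing outside $S$, the function $f(t)=\E_ST_\Gamma(g+ts)$ satisfies $f''\le N(s)^2$.
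\end{lemma}

\begin{proof}
Substitute $\psi+ts$ for $\psi$ in the integral defining $T_\Gamma(g+ts)$. The potentials become $\eta_x(\cdot+ts(x))$. They are unchanged outside $S$, and their joint law in $S$ is that of the $\eta_x$. After applying $\E_S$, the variable $t$ thus appears only in $\cE(\psi+ts)$. The second derivative of this function is at most $N(s)^2$, since $V''\le\Lambda$ and $U''\le1$.
\end{proof}

\begin{lemma}\label{release}
Let $\Gamma'\subset\Gamma$ and $\Xi=\Gamma\setminus\Gamma'$. There is $C_0$, depending only on $\Lambda$, such that
$$\E_\Xi T_{\Gamma'}(g)\le T_\Gamma(g)+C_0|\Xi|\qquad\mbox{for all }g\in\R^\Gamma.$$
\end{lemma}

\begin{proof}
By Jensen's inequality,
$$T_{\Gamma'}(g)\le\int_{[-1/2,1/2]^\Xi}\Big(T_\Gamma(g+\xi)+\sum_{x\in\Xi}\eta_x(g(x)+\xi(x))\Big)\,d\xi.$$
The operator $\E_\Xi$ removes the sum and does not affect $T_\Gamma$. Moreover, Lemma~\ref{shear} with $S=\Gamma$ gives $T_\Gamma(g+\xi)+T_\Gamma(g-\xi)\le2T_\Gamma(g)+C|\Xi|$.
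\end{proof}

The function $T_\Gamma$ need not be convex, but its expectation is.

\begin{lemma}\label{convex}
If $\kappa=0$, then $G(g)=\E T_\Gamma(g)$ is convex on $\R^\Gamma$ and invariant under addition of constants.
\end{lemma}

\begin{proof}
The invariance follows from the stationarity of the $\eta_x$.

Since $V$ is convex, the integrand $f$ in \eqref{pinned}, seen as a function of all the heights, satisfies
$$f(\psi\vee\psi')f(\psi\wedge\psi')\ge f(\psi)f(\psi').$$
This inequality is preserved when some variables are integrated out \cite[Proposition 3.2]{KR}. Hence $G(g\vee g')+G(g\wedge g')\le G(g)+G(g')$.

Both properties pass to the mollifications of the continuous function $G$. Their Hessians therefore have nonpositive off-diagonal entries and zero row sums. A symmetric matrix of this kind is positive semidefinite.
\end{proof}

\subsection{The free energy of the torus}

Let $F^\kappa(p)$ be the quantity \eqref{pinned} on $\T$ with $\Gamma=\emptyset$. We put
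$$F=F^1\qquad\mbox{and}\qquad\sigma_L(p)=L^{-2}\,\E F(p).$$
Note that $\PP$ is invariant under the translations of $\T$.

\begin{lemma}\label{apriori}
For all $p\in\R^2$ and $\kappa\in(0,1]$,
\begin{gather}
\lambda|p|^2-C\le\sigma_L(p)\le C(1+|p|^2),\label{growth}\\
\E F(p)\le\E F^\kappa(p)+CL\log(L/\kappa).\label{zero}
\end{gather}
Moreover, uniformly for $p$ in a bounded set,
\begin{equation}\label{moments}
\begin{gathered}
\EE|\nabla\psi(x)|^2\le C,\qquad\EE\,\eta_x(\psi(x))\ge-C,\\
\EE|\bar\psi|\le C\sqrt L\log L,\qquad\EE|\psi(x)|\le CL.
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
The upper bound in \eqref{growth} is Lemma~\ref{release} with $\Gamma=\T$ and $g=0$. Next,
$$\cE(\psi)\ge\lambda L^2|p|^2+\lambda\sum_e|\nabla_e\psi|^2+|\bar\psi|$$
when $\kappa=1$. Taking as variables $\bar\psi$ and the increments along a spanning tree, we find
$$\int\exp\Big(-\frac\lambda2\sum_e|\nabla_e\psi|^2-|\bar\psi|\Big)d\psi\le e^{CL^2}.$$
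The lower bound in \eqref{growth} now follows from $\E F\ge-\log\E\int e^{-H_p}$.

For any function $f$, Jensen's inequality also gives
\begin{equation}\label{jensen}
\EE f\le\E\log\mu_p(e^f)\le\E F+\log\E\int e^{f-H_p}\,d\psi.
\end{equation}
We take $f=\frac\lambda2\sum_e|\nabla_e\psi|^2$ and then $f=-\sum_x\eta_x(\psi(x))$. In both cases the right side is at most $CL^2(1+|p|^2)$. This proves the first two bounds in \eqref{moments}.

For $j\in\Z$, let $X_j$ be the free energy with $\kappa=0$ and with the integral restricted to $j\le\bar\psi<j+1$. The $X_j$ have the same law, and $F\le X_0+2L$. Also,
$$e^{-F^\kappa/L}\le\sum_je^{-X_j/L}e^{-\kappa(|j|-1)/L}.$$
By \eqref{conc}, $\E e^{-X_j/L}\le Ce^{-\E X_0/L}$. Hence $\E F^\kappa\ge\E X_0-L\log(CL/\kappa)$, which proves \eqref{zero}.

Finally, the first inequality in \eqref{jensen} gives
$$\tfrac12\EE U(\bar\psi)\le\E F-\E F^{1/2}\le CL\log L.$$
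Since $U(t)\ge\sqrt L|t|$, we get the third bound in \eqref{moments}. The fourth follows from the first and third.
\end{proof}

We now select the slopes of Theorem~\ref{ROUGH}, by the Aleksandrov--Bakelman--Pucci method of touching from below.

\begin{lemma}\label{slopes}
There is a compact set $\cP_L\subset\{|p|\le C\}$, of measure at least $c$, such that for each $p\in\cP_L$ there is $z\in\R^2$ with
\begin{equation}\label{curved}
\sigma_L(p+\theta)\ge\sigma_L(p)+z\cdot\theta+\frac\lambda2|\theta|^2\qquad\mbox{for all }\theta\in\R^2.
\end{equation}
\end{lemma}

\begin{proof}
Let $f(p)=\sigma_L(p)-\frac\lambda2|p|^2$. Define $\cP_L$ as the set of points which minimize $f(p)-q\cdot p$ for some $|q|\le1$. By \eqref{growth}, minimizers exist and $\cP_L$ is compact and uniformly bounded. Inequality \eqref{curved} holds with $z=q+\lambda p$.

The function $f-\frac\Lambda2|\cdot|^2$ is concave. Hence $f$ is differentiable at each $p\in\cP_L$, with gradient $q$. For two such pairs $(p,q)$, $(p',q')$ and any $y\in\R^2$,
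$$f(p)+q\cdot(p'-p)+q'\cdot(y-p')\le f(y)\le f(p)+q\cdot(y-p)+\frac\Lambda2|y-p|^2.$$
Choose $y-p'$ of length $|p-p'|$ in the direction of $q'-q$. We obtain $|q-q'|\le2\Lambda|p-p'|$. Since this Lipschitz map sends $\cP_L$ onto the unit disc, $|\cP_L|\ge\pi/(4\Lambda^2)$.
\end{proof}

\subsection{A lower bound in rectangles}

Let $B=\{0,\dots,R\}\times\{0,\dots,r\}$, with $2\le R\le r\le L/2$. To $g\in\R^{\partial B}$ we associate the tilt $\theta_B(g)=(\theta_B^1(g),\theta_B^2(g))$, where
$$\theta_B^1(g)=\frac1{Rr}\sum_{k=0}^{r-1}\big(g(R,k)-g(0,k)\big),\qquad\theta_B^2(g)=\frac{g(0,r)-g(0,0)}r.$$
We use the same notation for translates of $B$. In the next lemma, the values on the vertical sides are arbitrary.

\begin{lemma}\label{brick}
Suppose that $g$ is constant on each horizontal side of $B$, and let $p'=p+\theta_B(g)$. Then the free energy of $B$ satisfies
$$\frac{\E T_{\partial B}(g)}{Rr}\ge\sigma_L(p')-\frac{C\log R}R-\frac{C|p'|}{L^2}.$$
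\end{lemma}

\begin{proof}
We subtract $\theta_B(g)\cdot x$ from all heights and replace $p$ by $p'$. The expected free energy, which we call $G_B$, does not change. The new boundary values are the same on the two horizontal sides, and have equal averages over $0\le k<r$ on the two vertical sides.

We can thus stack $L/r$ copies of $B$, with independent disorder, into a cylinder. Let $G_{\rm cyl}$ be the expected free energy of the cylinder pinned on its two boundary circles, and let $g_0,g_1$ be the resulting values on these circles. We release the horizontal sides by Lemma~\ref{release}, and get
$$G_{\rm cyl}(g_0,g_1)\le\frac Lr\,(G_B+C_0R).$$
The function $G_{\rm cyl}$ is invariant under rotations of the cylinder. Averaging over them and using Lemma~\ref{convex}, we find $G_{\rm cyl}(0,0)\le G_{\rm cyl}(g_0,g_1)$.

Now $L/R$ cylinders form a torus pinned at zero on the lines $x_1\in R\Z$. Let $T^\kappa$ be its free energy. We have shown that
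\begin{equation}\label{glued}
\E T^0\le\frac{L^2}{Rr}\,(G_B+C_0R).
\end{equation}
Consider this pinned system with $\kappa=0$. The argument in \eqref{jensen} bounds the joint expectation of $\sum_e|\nabla_e\psi|^2$ by $CL^2(1+|p'|^2)$. That of $|\bar\psi|$ is then at most $CR(1+|p'|)$. For $\kappa=L^{-2}$, Jensen's inequality therefore gives $\E T^\kappa\le\E T^0+C(1+|p'|)$.

On the other hand, by \eqref{zero} and Lemma~\ref{release},
$$L^2\sigma_L(p')\le\E T^\kappa+C_0L^2/R+CL\log L.$$
We combine these bounds with \eqref{glued}.
\end{proof}

\section{Proof of Theorem \ref{ROUGH}}\label{SECROUGH}

We argue by induction on the scale. We record the heights of the surface along the joints of a brick wall. Then we alternately smooth these heights and average the disorder in larger and larger neighborhoods of the joints, at little cost in free energy. Once all the disorder has been averaged, Lemma~\ref{brick} and \eqref{curved} show that the bricks can only be slightly tilted.

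Fix $p\in\cP_L$ and $\zeta=\frac12+\delta\in(\frac12,1)$. Let $\|\cdot\|$ be the norm of $L^2(\PP)$. Let $A_a(x)$ be the average of $\psi$ over $x+\{0,\dots,a-1\}^2$, and put
$$w(a)=\max_{i=1,2}\|A_a(ae_i)-A_a(0)\|.$$
We claim that, for a constant $M\ge1$,
\begin{equation}\label{claim}
w(r)\le Mr^\zeta\qquad\mbox{for all }r\le L/2.
\end{equation}

Let $K,J\ge8$ be powers of $2$, to be chosen later. Until they are chosen, the constants $C$ do not depend on $K$, $J$ or $M$. By \eqref{moments}, $w(r)\le Cr$. So \eqref{claim} holds for $r<KJ$ if $M\ge CKJ$.

Let now $KJ\le r\le L/2$, and assume \eqref{claim} at all smaller scales. We set
$$R=r/K\qquad\mbox{and}\qquad\rho=R/J.$$

\medskip\noindent\emph{Step 1: coarse heights.}
Let $\psi_a$ be equal to $\lfloor A_a\rfloor$ at the nodes of the grid $a\Z^2$, and bilinear on each cell. Thus $\psi_1=\lfloor\psi\rfloor$. Each value of $A_{2a}$ is the average of four neighboring values of $A_a$. The induction hypothesis therefore gives, for $a\le R$ and all $x$,
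\begin{equation}\label{coarse}
a\|\nabla\psi_a(x)\|+\|\psi_{2a}(x)-\psi_a(x)\|+\|\psi(x)-\psi_a(x)\|\le CMa^\zeta.
\end{equation}
The bound on the last term follows from that on the second by summation.

An integer random variable of mean modulus at most $m$ has entropy at most $C\log(2+m)$. Let $Z$ be a connected set of at least $L/R$ nodes of the grid $a\Z^2$, with $a\le R$. We encode $\psi_a|_Z$ by one value and by its increments along a spanning tree. Using only \eqref{moments}, we obtain
\begin{equation}\label{entropy}
\Ent(\psi_a|_Z)\le C\log L+C|Z|\log R\le C|Z|\log R.
\end{equation}

For any set $Z$ of sites, let $\chi_a^Z=(1-\dist(\cdot,Z)/a)_+$. Suppose that a random function $u$ satisfies $\|u(x)\|+a\|\nabla u(x)\|\le CMa^\zeta$ within distance $a$ of $Z$. Since $\bar s^2\le a^{-2}\sum_xs(x)^2$ for every $s$, we have
\begin{equation}\label{cutoff}
\|N(\chi^Z_au)\|\le CMa^{\zeta-1}\,|\{\chi_a^Z>0\}|^{1/2}.
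\end{equation}

\medskip\noindent\emph{Step 2: the wall.}
Let $\Xi$ be the union of the horizontal segments
$$\{jR,\dots,(j+1)R\}\times\{y\},\qquad y\in\frac{jr}2+r\Z,\quad j\in\Z,$$
which we call rungs. They are well defined on $\T$ because $L/R$ is even. Distinct rungs are at distance at least $R$.

Let $\Gamma$ be the union of $\Xi$ and of the lines $x_1\in R\Z$. It is connected, $L\le|\Gamma|\le2L^2/R$, and it divides $\T$ into $L^2/(Rr)$ bricks of size $R\times r$. With $\kappa=1$, we define
$$D(g)=T_\Gamma(g)-\E_\Gamma F+C_0|\Gamma|,\qquad D_S(g)=\E_SD(g)\quad\mbox{for }S\supset\Gamma.$$
The integration $\E_S$ is always performed with $g$ fixed, before any random argument is substituted.

By Lemma~\ref{release}, $D_S\ge0$. If $f\ge0$ and $f''\le N^2$ on $\R$, then
$$0\le f(t)\le f(0)+\beta t+N^2t^2/2$$
for some $\beta$ and all $t$. This forces $\beta^2\le2N^2f(0)$, and so $f(1)^{1/2}\le f(0)^{1/2}+N$. Lemma~\ref{shear} thus yields
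\begin{equation}\label{lip}
D_S(g+s)^{1/2}\le D_S(g)^{1/2}+N(s)\qquad\mbox{if $s=0$ outside $S$}.
\end{equation}
Almost surely this holds for all $g$ and $s$, so both may be random.

Under $\mu_p$, the restriction $\psi|_\Gamma$ has density
$$f(g)=\exp\Big(F-T_\Gamma(g)-\sum_{x\in\Gamma}\eta_x(g(x))\Big).$$
Let $f_0$ be the density under which $g(0)/L$ and the increments of $g$ along a spanning tree of $\Gamma$ are independent, each with density $e^{-|t|}/2$. By the positivity of relative entropy and \eqref{moments},
$$-\EE\log f(\psi|_\Gamma)\le-\EE\log f_0(\psi|_\Gamma)\le C|\Gamma|.$$
Since $\EE\,\eta_x(\psi(x))\ge-C$, it follows that $\EE D(\psi)\le C|\Gamma|$. Applying \eqref{lip} with $S=\Gamma$ and $s=(\psi_1-\psi)1_\Gamma$, we get
\begin{equation}\label{start}
\EE D(\psi_1)\le CL^2/R.
\end{equation}

\medskip\noindent\emph{Step 3: averaging the disorder.}
Let $S_a=\{\dist(\cdot,\Gamma)<a\}$, so that $S_1=\Gamma$ and $|S_a|\le CaL^2/R$. Put
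$$E_a=\big(\EE D_{S_a}(\psi_a)\big)^{1/2}.$$
For $a<\rho$, we use \eqref{lip} and \eqref{cutoff} with $s=\chi_a^\Gamma\,(\psi_{2a}-\psi_a)$. This gives
$$\big(\EE D_{S_a}(\psi_{2a})\big)^{1/2}\le E_a+CMLR^{-1/2}a^\delta.$$

For $a\le R$, the set $\Gamma$ is a union of sides of cells of the grid $a\Z^2$. Hence $\psi_a|_\Gamma$ is determined by its values at the nodes in $\Gamma$. By \eqref{entropy},
$$\Ent(\psi_a|_\Gamma)\le\frac{CL^2\log R}{Ra}.$$
Moreover, $D_{S_{2a}}(g)-D_{S_a}(g)$ is the sum of $\E_{S_{2a}}T_\Gamma(g)-\E_{S_a}T_\Gamma(g)$ and of a centered variable which does not depend on $g$. So \eqref{conc} and Lemma~\ref{select} give
\begin{align*}
\EE D_{S_{2a}}(\psi_{2a})-\EE D_{S_a}(\psi_{2a})&\le C\Big(\frac{aL^2}R\cdot\frac{L^2\log R}{Ra}\Big)^{1/2}\\
&=\frac{CL^2\sqrt{\log R}}R.
\end{align*}
Consequently,
$$E_{2a}\le E_a+CLR^{-1/2}\big(Ma^\delta+(\log R)^{1/4}\big).$$
In the same way, averaging all the remaining disorder at once,
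$$\EE D_\T(\psi_\rho)\le E_\rho^2+C\Big(L^2\cdot\frac{L^2\log R}{R\rho}\Big)^{1/2}.$$
We sum over $a$, starting from \eqref{start}, and conclude that
\begin{equation}\label{averaged}
\big(\EE D_\T(\psi_\rho)\big)^{1/2}\le CLR^{-1/2}\big(M\rho^\delta+J^{1/4}\log^2R\big).
\end{equation}

\medskip\noindent\emph{Step 4: flattening the rungs.}
Near each rung, let $m$ be the value of $\psi_{R/4}$ at the left end of that rung. Define
$$s=\sum_{\rho\le a<R/4}\chi_a^\Xi\,(\psi_{2a}-\psi_a)+\chi_{R/4}^\Xi\,(m-\psi_{R/4}),\qquad g=\psi_\rho+s.$$
Then $g$ is constant on each rung. By \eqref{coarse}, $\|s(x)\|\le CMR^\zeta$, and \eqref{cutoff} applies to each term of $s$. Since $|\{\chi_a^\Xi>0\}|\le CaL^2/r$, we obtain
$$\|N(s)\|\le CMLr^{-1/2}R^\delta.$$
Together with \eqref{lip} and \eqref{averaged}, this yields
\begin{equation}\label{upper}
\EE D_\T(g)\le CL^2\omega^2,
\end{equation}
where
$$\omega=MR^{-1/2}\rho^\delta+R^{-1/2}J^{1/4}\log^2R+Mr^{-1/2}R^\delta.$$

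\medskip\noindent\emph{Step 5: the tilt of a brick.}
If we drop the nonnegative term $U$, then $T_\Gamma(g)$ becomes the sum of the free energies of the bricks. Also, $\sum_B\theta_B(g)=0$ by telescoping. Lemma~\ref{brick} and \eqref{curved} therefore give
$$D_\T(g)\ge\frac\lambda4\,Rr\sum_B|\theta_B(g)|^2-\frac{CL^2\log R}R$$
for every $g$ which is constant on each rung. By \eqref{upper}, some brick $B$ satisfies $\|\theta_B^1(g)\|\le C\omega$.

The function $s$ is nonzero on at most $CR$ sites of the vertical sides of $B$. Using \eqref{coarse} again, we find
$$\|\theta_B^1(\psi)-\theta_B^1(g)\|\le\frac{CM}R\Big(\rho^\zeta+\frac RrR^\zeta\Big)\le C\omega.$$
Hence $\|\theta^1_B(\psi)\|\le C\omega$. By translation invariance, this bound holds for every translate of $B$.

Now $A_r(re_1)-A_r(0)$ is $r$ times an average of such quantities, so its norm is at most $Cr\omega$. The same argument applies with the two coordinates exchanged. Thus $w(r)\le Cr\omega$, which implies
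$$\frac{w(r)}{Mr^\zeta}\le C\Big(K^{1/2}J^{-\delta}+\frac{K^{1/2}J^{1/4}}M\,\frac{\log^2r}{r^\delta}+K^{-\delta}\Big).$$
We choose first $K$, then $J$, and finally $M$, so that the right side is at most $1$ for every $r$. This proves \eqref{claim}.

\medskip
The bounds in \eqref{coarse} are now valid for all $a\le L/2$. Taking $a\le|x-y|<2a$, we deduce that $\|\psi(x)-\psi(y)\|\le C|x-y|^\zeta$. In particular $\|\psi(x)-\bar\psi\|\le CL^\zeta$, and the bound on $\EE|\psi(x)|$ follows from \eqref{moments}.\qed

\section{Proof of Theorem \ref{GIBBS}}

We first show that, at a typical site, two samples in the same environment are at bounded distance. A second moment computation then provides many slopes for which the surface passes near the origin with probability at least $1/2$. Finally we let $L\to\infty$.

\begin{lemma}\label{thermal}
Let $p\in\cP_L$. Given $\eta$, let $\psi,\psi'$ be independent samples of $\mu_p$. For every power of two $R\in[2,L/2]$ and every $x$,
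$$\PP\big(|\psi(x)-\psi'(x)|>2R\big)\le CR^{-1/3}.$$
\end{lemma}

\begin{proof}
Divide $\T$ into squares of side $R$. Let $\mathbf j(x)$ be the integer part of the average of $\psi$ over the square containing $x$. As in \eqref{entropy}, $\Ent\mathbf j\le CL^2R^{-2}\log R$. Theorem~\ref{ROUGH} with exponent $2/3$ gives
\begin{equation}\label{near}
\PP\big(|\psi(x)-\mathbf j(x)|>R-1\big)\le CR^{-2/3}.
\end{equation}

For deterministic $j:\T\to\Z$, set
$$Y_j=\sum_xW_x\big(1_{[j(x)-R,\,j(x)+R]}\big).$$
This is a Gaussian variable of variance $2RL^2$. By Lemma~\ref{select},
$$\EE|Y_{\mathbf j}|\le CL^2\sqrt{(\log R)/R}.$$
For fixed $\psi$, the covariance of $Y_j$ and $H_p(\psi)$ is
$$c_j(\psi)=\varepsilon\sum_x\int_{j(x)-R}^{j(x)+R}b(\psi(x)-k)\,dk.$$
We apply Gaussian integration by parts to $\E[Y_j\,\mu_p(\mathbf j=j)]$ and sum over $j$. The result is
$$\EE Y_{\mathbf j}=\EE c_{\mathbf j}(\psi')-\EE c_{\mathbf j}(\psi).$$

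Each integral in $c_j(\psi)$ belongs to $[0,1]$. It equals $1$ if $|\psi(x)-j(x)|\le R-1$, and $0$ if $|\psi(x)-j(x)|>R+1$. Dividing by $\varepsilon L^2$ and using \eqref{near}, we obtain
$$L^{-2}\sum_x\PP\big(|\psi'(x)-\mathbf j(x)|>R+1\big)\le CR^{-1/3}.$$
Together with \eqref{near}, this proves the desired bound on average over $x$. Translation invariance gives it for each $x$.
\end{proof}

From now on we fix $\zeta\in(1/2,2/3)$ and
$$\beta=\frac\zeta{1-\zeta}<2,\qquad0<\alpha<2-\beta.$$
We shall prove that
\begin{equation}\label{dimension}
\dim\Sigma_\zeta\ge\alpha\qquad\mbox{almost surely.}
\end{equation}
This is enough, since $\Sigma_\zeta$ increases with $\zeta$, while $2-\beta\to1$ as $\zeta\downarrow1/2$.

We need to place all slopes and heights in the same environment. Identify $\T$ with $Q=[0,L)^2\cap\Z^2$, and let $Q'=[L/4,3L/4)^2\cap\Z^2$. Given $p\in\cP_L$ and $t\in\R$, sample $\psi$ from the measure $\mu_p$ built with the potentials $\eta_x(\cdot+p\cdot x+t)$. Let $\mu_{p,t}$ be the law of
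$$\varphi(x)=\psi(x)+p\cdot x+t,\qquad x\in Q.$$
For fixed $(p,t)$, the shifted potentials have the same law as the original ones. So Theorem~\ref{ROUGH} and Lemma~\ref{thermal} apply to $\psi$. In terms of $\varphi$, the Hamiltonian agrees with \eqref{ham}, except for the edges that wrap around the torus and the term $U(\bar\psi)$.

Let $M$ be a new large constant. We call the sample \emph{flat at $x$} if $|\psi(x)|\le ML^\zeta$ and
\begin{equation}\label{flat}
\sum_{y\in Q,\ |y-x|\le n}|\psi(y)-\psi(x)|^2\le M^2n^{2+2\zeta}
\end{equation}
for every power of two $n\le L$. We apply Theorem~\ref{ROUGH} with an exponent in $(1/2,\zeta)$, and sum Markov's inequality over $n$. This shows that flatness at $x$ fails with $\PP$-probability at most $C/M$.

For $h\in\R$, let $I_{p,t}(x,h)$ be the indicator of the event
\begin{equation}\label{hit}
\mu_{p,t}\big(\mbox{flat at $x$ and }|\varphi(x)-h|\le M\big)\ge\tfrac12.
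\end{equation}
This is a function of the disorder only. We put
$$m_x(p)=\int_\R I_{p,t}(x,0)\,dt.$$

\begin{lemma}\label{second}
We can fix $M$ so that, for all large $L$, all $x\in Q'$ and all distinct $p,p'\in\cP_L$,
$$\E m_x(p)\ge1\qquad\mbox{and}\qquad\frac1{|Q'|}\sum_{y\in Q'}\E\,[m_y(p)m_y(p')]\le\frac C{|p-p'|^\beta}.$$
\end{lemma}

\begin{proof}
Translating the environment vertically, we see that
\begin{equation}\label{vertical}
\big(I_{p,t}(x,0),I_{p',t+u}(x,0)\big)\overset{\rm law}=\big(I_{p,0}(x,-t),I_{p',u}(x,-t)\big).
\end{equation}

Let $\varphi,\varphi'$ be independent samples of $\mu_{p,0}$. Consider the event that $\varphi$ is flat at $x$ and $|\varphi(x)-\varphi'(x)|\le M-1$. By Lemma~\ref{thermal}, we can fix $M$ so that this event has $\PP$-probability at least $3/4$ for all large $L$. Its conditional probability given $\eta$ is then at least $1/2$ on a set of environments of probability at least $1/2$.

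For such an environment, conditioning on $\varphi'(x)$ gives a number $h_0$ with
$$\mu_{p,0}\big(\mbox{flat at $x$ and }|\varphi(x)-h_0|\le M-1\big)\ge\tfrac12.$$
So $I_{p,0}(x,h)=1$ whenever $|h-h_0|\le1$. By \eqref{vertical}, $\E m_x(p)\ge1$.

For the second bound, let $\varphi\sim\mu_{p,0}$ and $\varphi'\sim\mu_{p',u}$ be independent given $\eta$. Let $Z_u$ be the set of $x\in Q'$ at which both samples are flat and $|\varphi(x)-\varphi'(x)|\le2M$. The indicator of \eqref{hit} is at most twice the probability appearing in it. Hence \eqref{vertical} gives
\begin{equation}\label{contact}
\sum_{x\in Q'}\E\,[m_x(p)m_x(p')]\le8M\int_\R\EE|Z_u|\,du.
\end{equation}

We bound $|Z_u|$ deterministically. Put $d=|p-p'|$. The first condition in the definition of flatness shows that $Z_u$ is empty unless
$$|u|\le C(dL+L^\zeta).$$
Let $x\ne y$ be in $Z_u$, and let $n$ be the least power of two with $n\ge2|x-y|$. Then $n\le L$, and the two squares in \eqref{flat} centered at $x$ and $y$ have at least $n^2/4$ common sites. Therefore
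$$|\psi(x)-\psi(y)|+|\psi'(x)-\psi'(y)|\le C|x-y|^\zeta.$$
Since $|\varphi-\varphi'|\le 2M$ at both points, it follows that
$$|(p-p')\cdot(x-y)|\le C|x-y|^\zeta.$$

Choose $i$ with $|p_i-p'_i|\ge d/2$, and let $\ell=d^{-1/(1-\zeta)}\ge c$. On each line parallel to $e_i$, the set $Z_u$ has diameter at most $C\ell$. Thus $|Z_u|\le CL\min(L,\ell)$. The right side of \eqref{contact} is then at most
$$CL\min(L,\ell)\,(dL+L^\zeta)\le CL^2(d\ell+\ell^\zeta)=2CL^2d^{-\beta}.\qedhere$$
\end{proof}

We now complete the proof of \eqref{dimension}. For a measure $\nu$ on $\R^2$, let
$$\mathcal I(\nu)=\iint|p-p'|^{-\alpha}\,d\nu(p)\,d\nu(p').$$
Since $\alpha+\beta<2$, Lemma~\ref{second} provides a deterministic $x_L\in Q'$ such that the random measure $\nu_L=m_{x_L}(p)1_{\cP_L}(p)\,dp$ satisfies
$$\E\,\nu_L(\R^2)\ge c\qquad\mbox{and}\qquad\E\,\mathcal I(\nu_L)\le C.$$
The supports are uniformly bounded, so that $\nu_L(\R^2)^2\le C\mathcal I(\nu_L)$. By the Paley--Zygmund and Markov inequalities, there are $c_1,C_1>0$ such that the event
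$$\mathcal A_L=\{\nu_L(\R^2)\ge c_1\mbox{ and }\mathcal I(\nu_L)\le C_1\}$$
has probability at least $c_1$ for all large $L$.

We carry out the construction in the translated box $Q-x_L$, which does not change its law. The distinguished site is now the origin, and the box contains $\{|x|\le L/4\}$.

With probability at least $c_1$, infinitely many $\mathcal A_L$ occur. Fix such an environment. Along a subsequence, $\nu_L$ converges weakly to a measure $\nu$ with mass at least $c_1$ and $\mathcal I(\nu)\le C_1$. By the energy criterion \cite[Chapter 8]{Mat}, the support of $\nu$ has Hausdorff dimension at least $\alpha$. We claim that this support is contained in $\Sigma_\zeta$.

Let $p$ be one of its points. Along a further subsequence, there are $p_L\to p$ and $t_L$ with $I_{p_L,t_L}(0,0)=1$. We extend configurations by zero outside the box, and regard $\mu_{p_L,t_L}$ as measures on the compact space $[-\infty,\infty]^{\Z^2}$. Let $\mu$ be a subsequential limit.

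By \eqref{flat} and \eqref{hit}, for each fixed $N$ the closed set
$$\Big\{\sum_{|x|\le n}|\varphi(x)-p\cdot x|^2\le Cn^{2+2\zeta}\mbox{ for all }1\le n\le N\Big\}$$
has measure at least $1/2$ when $L$ is large. Here $C$ does not depend on $N$. Hence $\mu(\Omega_{p,\zeta})\ge1/2$.

Let $\Delta$ be finite, with outer boundary $\partial\Delta$. For large $L$, the conditional law of $\varphi|_\Delta$ under $\mu_{p_L,t_L}$ has density proportional to $e^{-H_\Delta-U(\bar\psi)}$. Since $|U'|\le\sqrt L$, the function $U(\bar\psi)$ is $L^{-3/2}$-Lipschitz in each height. So this conditional law converges to $\gamma_\Delta^\varphi$ in total variation, uniformly when $\varphi|_{\partial\Delta}$ stays in a bounded set.

Let $f$ be continuous on $[-\infty,\infty]^\Delta$. Let $k$ be a continuous function of finitely many heights outside $\Delta$, which vanishes unless $\varphi|_{\partial\Delta}$ lies in a given bounded set. The kernel $\gamma_\Delta^\varphi$ depends continuously on finite boundary values. Passing to the limit, we obtain
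$$\int fk\,d\mu=\int\gamma_\Delta^\varphi(f)\,k\,d\mu.$$
Thus $\gamma_\Delta^\varphi$ is the conditional law under $\mu$ on the event that $\varphi|_{\partial\Delta}$ is finite. In particular, $\varphi|_\Delta$ is almost surely finite on that event.

It follows that $\Omega_{p,\zeta}$ agrees, up to a $\mu$-null set, with an event determined by the heights outside $\Delta$. Conditioning on $\Omega_{p,\zeta}$ therefore preserves the conditional law in $\Delta$. Since $\Delta$ is arbitrary, $\mu(\,\cdot\,|\,\Omega_{p,\zeta})$ is a Gibbs measure, and $p\in\Sigma_\zeta$ as claimed.

We have shown that $\dim\Sigma_\zeta\ge\alpha$ on an event of positive probability. The set $\Sigma_\zeta$ does not change when $\eta$ is translated by a vector of $\Z^2$. By ergodicity, the union of the translates of that event has probability one. This gives \eqref{dimension} and Theorem~\ref{GIBBS}.\qed

\section{Proof of Theorem \ref{DELOC}}

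We deform the surface upwards and downwards by a logarithmic cutoff, and move the disorder with it. Let
$$s(x)=\Big(1-\frac{\log(1+|x|)}{\log(1+n)}\Big)_+,\qquad v=\frac\Lambda2\sum_e|\nabla_es|^2\le\frac C{\log n}.$$
For $A\subset\R^\Delta$, define
$$Z_t(A)=\int_A\exp\Big(-\sum_eV(\nabla_e\varphi+t\nabla_es)-\sum_{x\in\Delta}\eta_x(\varphi(x))\Big)\,d\varphi,$$
where $e$ runs over the edges meeting $\Delta$ and $\varphi=\tau$ outside $\Delta$. Put $Z_t=Z_t(\R^\Delta)$ and $q_t=Z_t(|\varphi(0)|\le h)/Z_t$.

By the substitution used in Lemma~\ref{shear}, $\E\log Z_t$ does not depend on $t$, and
$$f(t):=\E q_t=\E\,\gamma^\tau_\Delta(|\varphi(0)-t|\le h).$$
In particular, $\int_\R f=2h$.

The bound $V''\le\Lambda$ and the Cauchy--Schwarz inequality give
$$Z_0(A)\le e^{vt^2}\sqrt{Z_t(A)Z_{-t}(A)}.$$
Taking $A=\R^\Delta$, we see that
$$X=vt^2+\log\frac{\sqrt{Z_tZ_{-t}}}{Z_0}$$
is nonnegative. Its mean is $vt^2$. Taking $A=\{|\varphi(0)|\le h\}$, we get
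$$q_0\le q_0e^{-X}+X\le\frac{q_t+q_{-t}}2+X.$$
Hence $f(0)\le\frac12(f(t)+f(-t))+vt^2$. Averaging over $t\in[0,t_0]$ yields $f(0)\le h/t_0+vt_0^2$. The choice $t_0=(\log n)^{1/3}$ ends the proof.\qed

\end{document}
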